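\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\adis}{d_{\fa}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\standing}[1]{\begin{center}\fbox{\begin{minipage}{.75\textwidth}#1\end{minipage}}\end{center}}

\title{Counting and equidistribution of closed geodesics in nonpositive curvature of any rank}
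\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a closed nonpositively curved manifold without local Euclidean factor and $h$ the entropy of its geodesic flow.
According to Margulis and Ricks, in rank one the number of free homotopy classes of length at most $T$ is equivalent to $e^{hT}/hT$.
We prove that in any rank this number is $(c+o(1))e^{hT}/hT$, where the integer $c\geq0$ is read from the action of $\pi_1(V)$ on simple roots and de Rham factors.
We deduce that in every rank there are irreducible cocompact lattices, containing outer isometries, whose conjugacy classes grow at the rate $h$ and obey an exact asymptotic formula.
\end{abstract}

\section{Introduction}

Let $X$ be a Hadamard manifold without Euclidean de Rham factor.
Let $\Gamma<\Isom(X)$ be a torsion-free, cocompact lattice and $V:=\Gamma\backslash X$.
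Denote by $h$ the volume entropy of $X$, which is also the topological entropy of the geodesic flow of $V$.

Free homotopy classes of loops in $V$ correspond to conjugacy classes $[\gamma]$ of $\Gamma$.
The closed geodesics in $[\gamma]$ have length $\ell(\gamma):=\inf_x d(x,\gamma x)$.
We study the growth of
$$[\Gamma](T):=\{[\gamma]\ |\ 0<\ell(\gamma)\leq T\}.$$

\subsection{Earlier works}

\paragraph{Rank one}
For hyperbolic surfaces, Huber \cite{Hu} proved in 1959 the prime geodesic theorem
\begin{equation}\label{eq-margulis}
|[\Gamma](T)|\sim\frac{e^{hT}}{hT}.
\end{equation}
It also follows from Selberg's trace formula \cite{Se}.
In 1969, Margulis \cite{Ma} obtained \eqref{eq-margulis} in negative curvature.
Building on the work of Knieper \cite{Kn98}, Ricks \cite{Ri} extended it to all nonpositively curved manifolds of rank one; see also Wu \cite{Wu21}.

\paragraph{Higher rank}
For higher rank symmetric spaces, Spatzier \cite{Sp} showed that $h$ is the growth rate of periodic flats, when each flat is weighted by its volume.
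Knieper \cite{Kn05} proved that the measure of maximal entropy is unique.
Deitmar \cite{De1} and Dang--Li \cite{DL} obtained asymptotic formulas with volume weights, and Deitmar \cite{De2} also counted geodesics in singular directions.

Much less is known without weights.
For irreducible lattices in a connected semisimple group of rank $r$, Dang and Li proved
\begin{equation}\label{eq-DL}
|[\Gamma](T)|\ll e^{hT}T^{-(r+1)/2},
\end{equation}
and suggested that this is the true order.
Following Knieper, they point out that even the exponential growth rate of $|[\Gamma](T)|$ is unknown for higher rank lattices.
A Margulis-type formula for all compact higher rank locally symmetric spaces is announced in the preprint \cite{Wu22}, but \eqref{eq-DL} shows that \eqref{eq-margulis} cannot hold in that generality.

\subsection{Main results}

In this article, we decide for which manifolds $V$ the formula \eqref{eq-margulis} holds.
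Write
$$X=X_0\times Y_1\times\dots\times Y_k,$$
where $X_0$ is symmetric (possibly a point) and the $Y_i$ are irreducible and not symmetric.
Let $\Pi$ be the disjoint union of the set of simple roots of $X_0$ and of $\{1,\dots,k\}$.
Its cardinality $r$ is the rank of $X$.
Isometries permute $\Pi$ (Cf. \S\ref{sec-background}), which defines a homomorphism $\theta:\Isom(X)\to\mathfrak S(\Pi)$.

\begin{defin}[Cyclic elements]
An isometry $\gamma$ is \emph{cyclic} if $\theta(\gamma)$ is an $r$-cycle.
We denote by $c(\Gamma)$ the number of conjugacy classes of the finite group $\Theta:=\theta(\Gamma)$ which consist of $r$-cycles.
\end{defin}

\paragraph{Main counting result}

\begin{theorem}\label{thm-count}
Let $X$ be a Hadamard manifold without Euclidean factor and $\Gamma<\Isom(X)$ a torsion-free, cocompact lattice. Then, as $T\to\infty$,
$$|[\Gamma](T)|=\big(c(\Gamma)+o(1)\big)\frac{e^{hT}}{hT}.$$
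If $X$ is symmetric and $r\geq2$, the term $o(1)$ is $O(T^{-1/2})$.
\end{theorem}

Hence \eqref{eq-margulis} holds if and only if $c(\Gamma)=1$. This is automatic in rank one.
The next result shows that $c(\Gamma)>0$ also occurs for irreducible lattices of every rank.
We denote Euler's function by $\varphi$.

\begin{theorem}\label{thm-examples}
Let $X$ be symmetric of non-compact type and of rank $r\geq2$.
If $c(\Gamma)>0$ for some $\Gamma$, then $X$ is a power $Y^q$ of an irreducible space $Y$ which has rank one or root system $A_2$.
Conversely, for every such $X$ there is a torsion-free, cocompact, irreducible lattice $\Gamma<\Isom(X)$ such that
$$|[\Gamma](T)|\sim\varphi(r)\,\frac{e^{hT}}{hT}.$$
\end{theorem}

For instance, \eqref{eq-margulis} holds for some compact quotients of $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$, and it holds with a factor $2$ for some irreducible quotients of $(\mathbb H^2)^3$.
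To our knowledge, these are the first irreducible higher rank lattices for which the growth rate of $|[\Gamma](T)|$ is determined.

\paragraph{A Selberg zeta function}
Assume that $X$ is symmetric and $r\geq2$.
A cyclic class contains exactly one closed geodesic (Lemma \ref{lem-axis}).
Denote by $\ell_0(\gamma)$ its primitive length and by $P_\gamma$ the contracting part of its linearised Poincar\'e map.
The group $\Theta$ acts on the cover $V_1:=(\Gamma\cap\ker\theta)\backslash X$, hence on each eigenspace $E_\mu$ of the Laplacian $\Delta\geq0$ of $V_1$. Set
$$m(\mu):=\sum_{[\sigma]}\tr(\sigma|E_\mu),\qquad \xi_\mu:=\sqrt{\mu-h^2/4},$$
where $[\sigma]$ runs over the conjugacy classes of $r$-cycles in $\Theta$. Note that $m(0)=c(\Gamma)$.

\begin{theorem}\label{thm-trace}
Assume that $X$ is symmetric and $r\geq2$.
\begin{itemize}
\item[(i)] For every even $g\in C_c^\infty(\R)$, with $\hat g(\xi):=\int g(t)e^{i\xi t}\dd t$,
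\begin{equation}\label{eq-trace}
\sum_\mu m(\mu)\,\hat g(\xi_\mu)=\sum_{[\gamma]\ \mathrm{cyclic}}\frac{\ell_0(\gamma)\,e^{-h\ell(\gamma)/2}}{\det(1-P_\gamma)}\,g(\ell(\gamma)).
\end{equation}
\item[(ii)] There exists $u>0$ such that the number of cyclic classes in $[\Gamma](T)$ is
$$c(\Gamma)\,\mathrm{li}(e^{hT})+O(e^{(h-u)T}).$$
\item[(iii)] The function
$$Z(z):=\exp\Big(-\sum_{[\gamma]\ \mathrm{cyclic}}\frac{\ell_0(\gamma)}{\ell(\gamma)}\,\frac{e^{-z\ell(\gamma)}}{\det(1-P_\gamma)}\Big),\qquad \mathrm{Re}\,z>h,$$
extends meromorphically to $\mathbb C$, with divisor $\sum_\mu m(\mu)\big([\frac h2+i\xi_\mu]+[\frac h2-i\xi_\mu]\big)$.
In particular, all but finitely many of its zeros and poles lie on the line $\mathrm{Re}\,z=h/2$.
\end{itemize}
\end{theorem}

\paragraph{Main equidistribution result}
Choose a closed geodesic in each non-trivial class $[\gamma]$ and denote by $\mathcal P_\gamma$ the flow-invariant probability measure on $T^1V$ that it carries.
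We obtain Bowen's equidistribution formula, without volume weights.

\begin{theorem}\label{thm-equi}
Assume that $X$ is symmetric and $c(\Gamma)>0$. Let $m_\Gamma$ be the measure of maximal entropy of the geodesic flow. Then for every continuous function $f$ on $T^1V$,
$$\frac{hT}{e^{hT}}\sum_{[\gamma]\in[\Gamma](T)}\int f\dd\mathcal P_\gamma\xrightarrow[T\to\infty]{}c(\Gamma)\int f\dd m_\Gamma.$$
\end{theorem}

\begin{rem}
1. If $r\geq2$ and $c(\Gamma)>0$, then almost every class is cyclic, and the finite cover $V_1$ has asymptotically fewer classes than $V$.
So the order of magnitude in \eqref{eq-DL} is not valid for all closed locally symmetric manifolds, and the order of $|[\Gamma](T)|$ is not a commensurability invariant.

2. We do not settle the growth rate problem for all lattices.
When $c(\Gamma)=0$, we only prove an upper bound.
This includes the higher rank lattices contained in $\Isom(X)^0$, which are those considered in \cite{DL}.
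For such an irreducible lattice, a rate smaller than $h$ would force the periodic tori to have exponentially large volume on average.
These volumes are regulators, and the analogous question is open already for real quadratic fields; see \cite{Di} for recent progress.
\end{rem}

\subsection{Overview of the proofs}

In a symmetric space, the translation vector of $\gamma$ is fixed by $\theta(\gamma)$.
If $\gamma$ is cyclic, this forces it to point in the direction of maximal volume growth, and the centralizer of $\gamma$ in $\Gamma$ is infinite cyclic.
The volume weight is then the length of a geodesic, so it can be removed.

To count cyclic classes, we apply Selberg's method to a function of the Laplacian composed with a deck transformation.
This is a twisted trace formula, of the kind used for cyclic base change \cite{La} and for the symmetric square lift \cite{Fl}; general twisted orbital integrals are computed in \cite{Li}.
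For non-symmetric factors, we use the norm map of base change theory to reduce to the theorem of Ricks.

It remains to show that the other classes are negligible.
We extend \eqref{eq-DL} to reducible lattices and to all components of $\Isom(X)$.
As in \cite{DL}, we separate the classes according to whether their centralizer contains a short element.

\subsection*{Organization of the paper}
Section \ref{sec-background} collects the facts we use.
In Section \ref{sec-trace}, we prove Theorem \ref{thm-trace}.
Section \ref{sec-upper} contains the upper bound, and Section \ref{sec-cyclic} completes the proof of Theorem \ref{thm-count}.
Theorems \ref{thm-equi} and \ref{thm-examples} are proved in Sections \ref{sec-equi} and \ref{sec-examples}.

\paragraph{Notation.}
The constants in $\ll$ and $O(\cdot)$ may depend on $X$ and $\Gamma$, and $T$ is large.
The letter $u$ stands for a positive constant which may decrease from line to line.
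We write $\Gamma_\gamma$ for the centralizer of $\gamma$ in $\Gamma$.
A \emph{$\Lambda$-class} is an orbit under conjugation by a group $\Lambda$.

\section{Background}\label{sec-background}

General references for this section are \cite{BGS} and \cite{Eb2}.

\paragraph{Minimal sets}
If $\gamma$ belongs to a cocompact lattice, possibly with torsion, the set $\Min(\gamma):=\{x\ |\ d(x,\gamma x)=\ell(\gamma)\}$ is non-empty, closed and convex.
If $\ell(\gamma)>0$, it is the union of the axes of $\gamma$, which are parallel.
If $\beta$ and $\gamma$ commute, their minimal sets meet.
Since $X$ has no Euclidean factor, $\Min(\gamma)\neq X$ for $\gamma\neq1$.
If $X$ is symmetric, $\Min(\gamma)$ is a complete totally geodesic submanifold.

If $\Gamma$ is torsion-free and $\gamma$ has a unique axis, then $\Gamma_\gamma$ acts freely by translations on this axis, so it is infinite cyclic.

\paragraph{Splitting}
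We use the rank rigidity theorem \cite{Ba}, \cite{BS} and Eberlein's splitting theorem \cite{Eb1}, \cite{Eb2} in the following form.

\begin{theorem}\label{thm-split}
Each $Y_i$ has rank one and a discrete isometry group.
The groups $\Gamma_0:=\Gamma\cap\Isom(X_0)^0$ and $\Lambda_i:=\Gamma\cap\Isom(Y_i)$ are cocompact lattices, and
$\Gamma':=\Gamma_0\times\Lambda_1\times\dots\times\Lambda_k$
is a normal subgroup of finite index in $\Gamma$.
\end{theorem}

The square of the entropy of a product is the sum of the squares of the entropies of its factors.

\paragraph{Counting in rank one}

\begin{theorem}\label{thm-rankone}
Let $Y$ be the universal cover of a closed nonpositively curved manifold of rank one and of entropy $h_Y>0$. Let $L<\Isom(Y)$ be a cocompact lattice.
\begin{itemize}
\item[(a)] \cite{GY} The group $L$ has $O(e^{h_Yt}/(1+t))$ conjugacy classes of length at most $t$.
\item[(b)] \cite{Ri}, \cite[Theorem 1]{Wu21} If $L$ is torsion-free, then $|[L](t)|\sim e^{h_Yt}/h_Yt$.
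\item[(c)] \cite{Kn98} If $L$ is torsion-free, then only $O(e^{(h_Y-u)t})$ classes of $[L](t)$ contain a closed geodesic of rank at least two. The elements of the other classes have a unique axis.
\end{itemize}
\end{theorem}

\paragraph{Weyl chambers}
Until the end of this section, $X$ is symmetric.
Let $G:=\Isom(X)^0=NAK$ be an Iwasawa decomposition, where $K$ fixes $o\in X$.
Endow $\fa=\mathrm{Lie}\,A\subset\mathfrak p=T_oX$ with the Riemannian scalar product.
Denote by $\fa^+$ the closed positive chamber, by $\fa^{++}$ its interior, and by $2\rho$ the sum of the positive roots with multiplicities.
Then $2\rho=h\langle H,\cdot\rangle$ for a unit vector $H\in\fa^{++}$.

Let $\hat M$ be the stabilizer in $\Isom(X)$ of the geometric Weyl chamber $\exp(\fa^+)o$.
It is compact, fixes $o$, normalizes $A$ and $N$, and permutes $\Pi$.
We have $\Isom(X)=G\hat M$, and $G\cap\hat M$ acts trivially on $\fa$.
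This defines $\theta$ on $\Isom(X)/G$.
We also view $\theta(\gamma)$ as an orthogonal map of $\fa$. It fixes $H$.
If $\theta(\gamma)$ has $s$ cycles, fixed points included, then its fixed space $\fa^{\theta(\gamma)}$ has dimension $s$.

\paragraph{Translation vector}
Denote by $\adis:X\times X\to\fa^+$ the $G$-invariant map such that $\adis(o,e^vo)=v$ for $v\in\fa^+$.
It is $1$-Lipschitz in each variable and $\adis(\gamma x,\gamma y)=\theta(\gamma)\adis(x,y)$.
By the integration formula in polar coordinates, for every discrete group $\Gamma$, all $v\in\fa$ and $R>0$,
\begin{equation}\label{eq-local}
\big|\{\gamma\in\Gamma\ |\ \|\adis(o,\gamma o)-v\|\leq R\}\big|\ll_R e^{h\langle H,v\rangle}.
\end{equation}
For $\gamma$ in a cocompact lattice, set $\lambda(\gamma):=\adis(x,\gamma x)$ for any $x\in\Min(\gamma)$.

\begin{lem}\label{lem-axis}
We have $\lambda(\gamma)\in\fa^{\theta(\gamma)}$.
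If $\lambda(\gamma)\in\fa^{++}$, then after conjugation by an element of $G$,
$$\gamma=e^{\lambda(\gamma)}m\ \text{ with } m\in\hat M,\qquad\Min(\gamma)=\exp(\fa^{\theta(\gamma)})o.$$
In particular, if $\gamma$ is cyclic and $\ell(\gamma)>0$, then $\lambda(\gamma)=\ell(\gamma)H$ and $\gamma$ has a unique axis.
\end{lem}

\begin{proof}
Let $x\in\Min(\gamma)$. The points $x,\gamma x,\gamma^2x$ are equally spaced on a geodesic, so $\lambda(\gamma)=\adis(\gamma x,\gamma^2x)=\theta(\gamma)\lambda(\gamma)$.

Assume that $\lambda:=\lambda(\gamma)$ is regular. After conjugation, $x=o$ and $\gamma o=e^\lambda o$.
Then $m:=e^{-\lambda}\gamma$ fixes the axis $e^{\R\lambda}o$ pointwise.
So it preserves the unique chamber based at $o$ that contains $e^\lambda o$, i.e. $m\in\hat M$.
All geodesics parallel to this axis lie in $Ao$, where $\gamma$ acts by $v\mapsto\theta(\gamma)v+\lambda$.
This gives $\Min(\gamma)$. If $\gamma$ is cyclic, then $\fa^{\theta(\gamma)}=\R H$.
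\end{proof}

\section{A trace formula for cyclic elements}\label{sec-trace}

\standing{In this section, $X$ is symmetric, $r\geq2$ and $\Gamma$ is torsion-free. In particular, cyclic elements of $\Gamma$ have positive length.}

Fix an even $g\in C_c^\infty(\R)$ and consider
$$K_g:=\hat g\big(\sqrt{\Delta-h^2/4}\big)=\int g(t)\cos\big(t\sqrt{\Delta-h^2/4}\big)\dd t.$$
By finite propagation speed, on $X$ this operator has a smooth kernel $k(x,y)$ which vanishes when $d(x,y)$ is large. The kernel is invariant under all isometries.
It multiplies every smooth eigenfunction of eigenvalue $h^2/4+\xi^2$ by $\hat g(\xi)$, and its sum over a lattice is the kernel of $K_g$ on the quotient.

\subsection{Orbital integrals}

\begin{lem}\label{lem-orbital}
For every cyclic $\gamma\in\Gamma$, with $\ell=\ell(\gamma)$ and $\ell_0=\ell_0(\gamma)$,
$$\int_{\Gamma_\gamma\backslash X}k(x,\gamma x)\dd x=\frac{\ell_0\,e^{-h\ell/2}\,g(\ell)}{r\,\det(1-P_\gamma)}.$$
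\end{lem}

\begin{proof}
Normalise the Haar measure of $N$ so that the Riemannian volume is $\dd v\dd n$ in the coordinates $x=e^vno$.
In the coordinates $x=ne^vo$, it is $e^{-2\rho(v)}\dd n\dd v$.
Set $b(x):=\langle H,v\rangle$ and
$$\Phi(t):=\int_{H^\perp}\int_Nk(o,e^{tH+v}no)\dd n\dd v.$$
On $N$-invariant functions, $-\Delta$ acts as the Euclidean Laplacian of $\fa$ minus $h\,\partial_H$.
Hence $e^{(h/2+i\xi)b}$ is an eigenfunction of eigenvalue $h^2/4+\xi^2$.
Applying $K_g$ to it and evaluating at $o$ gives $\hat g(\xi)=\int\Phi(t)e^{ht/2}e^{i\xi t}\dd t$. Therefore
\begin{equation}\label{eq-abel}
\Phi(t)=e^{-ht/2}g(t).
\end{equation}

By Lemma \ref{lem-axis}, we may assume that $\gamma=e^{\ell H}m$ with $m\in\hat M$. Then $P_\gamma=\mathrm{Ad}(\gamma^{-1})|_{\mathrm{Lie}\,N}$.
The group $\Gamma_\gamma$ is generated by an element of $e^{\ell_0H}\hat M$, which adds $\ell_0$ to $b$.
So $\{0\leq b<\ell_0\}$ is a fundamental domain.
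With $S:=\{v\in\fa\ |\ 0\leq\langle H,v\rangle<\ell_0\}$, the integral equals
$$\int_S\int_Nk\big(e^vo,\ \gamma\,(\gamma^{-1}n^{-1}\gamma n)\,e^vo\big)\,e^{-2\rho(v)}\dd n\dd v.$$
Since $P_\gamma$ is contracting, the map $n\mapsto n':=\gamma^{-1}n^{-1}\gamma n$ is a diffeomorphism of $N$ with constant Jacobian $\det(1-P_\gamma)>0$, as one sees along the lower central series.
Next, put $n'=e^vn''e^{-v}$, so that $\dd n'=e^{2\rho(v)}\dd n''$.
Since $m$ fixes $o$ and preserves the Haar measure of $N$, we obtain
$$\frac1{\det(1-P_\gamma)}\int_S\int_Nk\big(o,\ e^{\ell H+(\theta(\gamma)-1)v}\,n\,o\big)\dd n\dd v.$$
The integrand does not depend on $\langle H,v\rangle$.
The eigenvalues of $\theta(\gamma)$ on $H^\perp$ are the $r$-th roots of unity different from $1$, so $|\det(\theta(\gamma)-1)|=r$ on $H^\perp$.
The last double integral is thus $\ell_0\Phi(\ell)/r$, and we conclude by \eqref{eq-abel}.
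\end{proof}

\subsection{Proof of Theorem \ref{thm-trace}}

\paragraph{The trace formula}
For $\sigma\in\Theta$, the operator $\sigma\circ K_g$ on $L^2(V_1)$ has the smooth kernel $\sum_{\theta(\gamma)=\sigma}k(x,\gamma y)$.
We sum its trace over all $r$-cycles $\sigma\in\Theta$.
An $r$-cycle generates its own centralizer in $\mathfrak S(\Pi)$, so its class in $\Theta$ has $|\Theta|/r$ elements. Hence
$$\frac{|\Theta|}r\sum_\mu m(\mu)\hat g(\xi_\mu)=|\Theta|\int_V\sum_{\gamma\ \mathrm{cyclic}}k(x,\gamma x)\dd x=|\Theta|\sum_{[\gamma]\ \mathrm{cyclic}}\int_{\Gamma_\gamma\backslash X}k(x,\gamma x)\dd x.$$
Lemma \ref{lem-orbital} now gives (i).

\paragraph{The prime geodesic theorem}
Every class has a representative with an axis at bounded distance from $o$.
So by \eqref{eq-local} and Lemma \ref{lem-axis}, there are $O(e^{hT})$ cyclic classes in $[\Gamma](T)$. Set
$$\psi(T):=\sum_{[\gamma]\in[\Gamma](T)\ \mathrm{cyclic}}\ell_0(\gamma)\,\frac{1+e^{-h\ell(\gamma)}}{\det(1-P_\gamma)}.$$
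Let $\phi\geq0$ be smooth, even, of integral $1$ and supported in $[-1,1]$.
For $0<\varepsilon<1$, let $g$ be the convolution of $2\cosh(ht/2)\mathbf 1_{[-T,T]}(t)$ with $\varepsilon^{-1}\phi(t/\varepsilon)$.
The right hand side of \eqref{eq-trace} lies between $(1-O(\varepsilon))\psi(T-\varepsilon)$ and $(1+O(\varepsilon))\psi(T+\varepsilon)$. On the left hand side,
$$\hat g(\xi)=\hat\phi(\varepsilon\xi)\sum_\pm\int_{-T}^Te^{(h/2\pm i\xi)t}\dd t.$$
The eigenvalue $0$ contributes $c(\Gamma)e^{hT}/h+O(\varepsilon e^{hT}+T)$.
The finitely many eigenvalues in $(0,h^2/4]$ contribute $O(e^{(h-u)T})$.
Since $|m(\mu)|\leq c(\Gamma)\dim E_\mu$, Weyl's law bounds the remaining terms by $O(e^{hT/2}\varepsilon^{-\dim X})$.
We take $\varepsilon=\exp(-hT/(2\dim X+2))$ and use these estimates at $T\pm\varepsilon$. This yields
$$\psi(T)=c(\Gamma)e^{hT}/h+O(e^{(h-u)T}).$$
We have $\det(1-P_\gamma)=1+O(e^{-u\ell(\gamma)})$.
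A root of a cyclic element is cyclic, so only $O(Te^{hT/2})$ classes in the sum are not primitive.
Therefore the sum of the lengths $\ell(\gamma)$ of the cyclic classes in $[\Gamma](T)$ satisfies the same estimate as $\psi(T)$. Partial summation gives (ii).

\paragraph{The zeta function}
The number $m(\mu)$ is a sum of $r$-th roots of unity.
It is Galois invariant, because $\sigma\mapsto\sigma^j$ permutes the classes of $r$-cycles when $j$ is prime to $r$. So $m(\mu)\in\Z$.

Let $\chi$ be smooth on $[0,\infty)$, vanishing near $0$ and equal to $1$ from the systole of $V$ onwards.
For $\mathrm{Re}\,w>h/2$, formula \eqref{eq-trace} extends to $g(t)=\chi(|t|)e^{-w|t|}$, by smooth truncation and dominated convergence.
Its right hand side is $(Z'/Z)(h/2+w)$. Integration by parts gives
$$\hat g(\xi)=\sum_\pm\frac{\Psi(w\pm i\xi)}{w\pm i\xi},\qquad\Psi(w):=\int_0^\infty\chi'(t)e^{-wt}\dd t.$$
The function $\Psi$ is entire, decays rapidly in vertical strips, and $\Psi(0)=1$.
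By Weyl's law, the left hand side of \eqref{eq-trace} is meromorphic on $\mathbb C$.
Its poles are simple, and each $\mu$ contributes the integer $m(\mu)$ to the residues at $w=i\xi_\mu$ and at $w=-i\xi_\mu$.
This proves (iii). \qed

\section{Counting non-cyclic conjugacy classes}\label{sec-upper}

The goal of this section is the following extension of \eqref{eq-DL}.

\begin{prop}\label{prop-upper}
Under the hypotheses of Theorem \ref{thm-count}, the number of classes $[\gamma]\in[\Gamma](T)$ such that $\theta(\gamma)$ has $s$ cycles is $O(e^{hT}T^{-(s+1)/2})$.
If $X$ is symmetric, this also holds for cocompact lattices with torsion.
\end{prop}

We will use twice the elementary estimate, valid for any unit vector $e_1\in\R^s$,
\begin{equation}\label{eq-laplace}
\int_{\{v\in\R^s,\ \|v\|\leq T\}}e^{h\langle e_1,v\rangle}\dd v\ll T^{(s-1)/2}e^{hT}.
\end{equation}

\subsection{Volume growth of totally geodesic submanifolds}

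The next lemma is known. We give a proof in order to have uniform constants.

\begin{lem}\label{lem-gap}
Let $X$ be symmetric of non-compact type. There exist $\eta,C>0$ such that in every complete totally geodesic submanifold $F\subsetneq X$, balls of radius $T$ have volume at most $Ce^{(h-\eta)T}$.
\end{lem}

\begin{proof}
Let $v$ be a unit tangent vector of $F$. Using $G$, we may assume that $o\in F$ and $v\in\fa^+$.
The Jacobi operator of $v$ vanishes on $\fa$, equals $-\alpha(v)^2$ on the root space $\mathfrak p_\alpha\subset\mathfrak p$, and preserves $T_oF$.
So the volume density of $F$ at $\exp(tv)$, in polar coordinates, is $O((1+t)^{\dim X}e^{\kappa t})$, where $\kappa$ is the sum with multiplicities of the numbers $\alpha(v)$ occurring in $T_oF$.

We claim that $\kappa\leq2\rho(v)-\min_{\alpha>0}\alpha(v)$.
This is clear if $v$ is singular.
If $v$ is regular and the claim fails, then $T_oF$ contains every $\mathfrak p_\alpha$.
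As a Lie triple system, it then contains $[w,[w,v]]$ for every $w\in\mathfrak p_\alpha\setminus\{0\}$.
This is a non-zero multiple of the vector of $\fa$ dual to $\alpha$, so $T_oF=\mathfrak p$, a contradiction.

The function $2\rho(v)-\min_{\alpha>0}\alpha(v)$ is continuous and less than $h$ on the compact set of unit vectors of $\fa^+$. The lemma follows.
\end{proof}

\subsection{The symmetric case}

Let $X$ be symmetric and $\Gamma$ a cocompact lattice, possibly with torsion. Fix $D>0$ such that $\Gamma B(o,D)=X$.
Denote by $\mathcal E$ the set of $\gamma\in\Gamma$ such that $\theta(\gamma)$ has $s$ cycles, $\ell(\gamma)\leq T$ and $d(o,\Min(\gamma))\leq D$.
Every class that we want to count meets $\mathcal E$.

For $\gamma\in\mathcal E$, the vector $\adis(o,\gamma o)$ is at distance at most $2D$ from $\lambda(\gamma)\in\fa^{\theta(\gamma)}$. By \eqref{eq-local} and \eqref{eq-laplace},
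\begin{equation}\label{eq-E}
|\mathcal E|\ll T^{(s-1)/2}e^{hT}.
\end{equation}
Set $\varepsilon:=\eta/4h$. We say that $[\gamma]$ is \emph{unbalanced} if $\Gamma_\gamma$ contains an element $\beta\neq1$ with $\ell(\beta)\leq\varepsilon T$.

\paragraph{Singular classes}
Since $H$ is regular, \eqref{eq-local} shows that only $O(e^{(h-u)T})$ elements of $\mathcal E$ have $\lambda(\gamma)\in\partial\fa^+$.

\paragraph{Unbalanced classes}
Choose $x\in\Min(\beta)\cap\Min(\gamma)$. After conjugating $\beta$ and $\gamma$ simultaneously, $d(o,x)\leq D$.
Then $d(o,\beta o)\leq\varepsilon T+2D$, which leaves $O(e^{2h\varepsilon T})$ choices for $\beta$.

Fix $\beta$ and let $x_\beta$ be the projection of $o$ on $F:=\Min(\beta)\subsetneq X$.
The point $\gamma x$ lies in the ball of $F$ of center $x_\beta$ and radius $T+2D$, and $d(\gamma o,\gamma x)\leq D$.
Small balls of $F$ have at least the Euclidean volume, so by Lemma \ref{lem-gap} this ball is covered by $O(e^{(h-\eta)T})$ unit balls.
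This bounds the number of choices for $\gamma$.
Altogether, there are $O(e^{(h-\eta/2)T})$ unbalanced classes.

\paragraph{Remaining classes}
Let $\gamma\in\mathcal E$ represent one of them. By Lemma \ref{lem-axis}, $\Min(\gamma)$ is a flat of dimension $s$.
It contains $\gg T^s$ points $x_i$ whose mutual distances lie in $[3D,\varepsilon T-2D]$.
Choose $g_i\in\Gamma$ with $d(g_io,x_i)\leq D$. The $g_i$ are distinct and $g_i^{-1}\gamma g_i\in\mathcal E$.
If $g_i^{-1}\gamma g_i=g_j^{-1}\gamma g_j$ with $i\neq j$, then $\beta:=g_jg_i^{-1}$ commutes with $\gamma$ and $\ell(\beta)\leq d(g_io,g_jo)\leq\varepsilon T$, which is excluded.

So each remaining class has $\gg T^s$ elements in $\mathcal E$.
By \eqref{eq-E}, there are $O(T^{-(s+1)/2}e^{hT})$ such classes. This proves Proposition \ref{prop-upper} for symmetric spaces.

\subsection{The general case}

Let $\gamma\in\Gamma$, and suppose that it permutes cyclically the factors $Y_1,\dots,Y_q$.
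Restrict it to $Y_1\times\dots\times Y_q$ and set $\Lambda:=\Lambda_1\times\dots\times\Lambda_q$.
For $\delta\in\Lambda\gamma$, define the \emph{norm} $\Nm\delta:=\delta^q|_{Y_1}$.

\begin{lem}\label{lem-norm}
The norm induces a bijection from the $\Lambda$-classes in $\Lambda\gamma$ to the $\Lambda_1$-classes in $\Lambda_1\Nm\gamma$.
Furthermore, $\ell(\Nm\delta)=\sqrt q\,\ell(\delta)$. If $\Nm\delta$ has a unique axis, then so has $\delta$.
\end{lem}

\begin{proof}
Number the factors by $\Z/q\Z$ so that $\gamma$ is a tuple of isometries $\gamma_i:Y_i\to Y_{i+1}$.
Then $\delta=(\delta_i)$ with $\delta_i\in\Lambda_{i+1}\gamma_i=\gamma_i\Lambda_i$, and $\Nm\delta=\delta_q\cdots\delta_1$.
Conjugation by $(a_i)\in\Lambda$ replaces $\delta_i$ with $a_{i+1}\delta_ia_i^{-1}$.
Given $a_1$, there is a unique choice of $a_2,\dots,a_q$ which makes $\delta_i=\gamma_i$ for all $i<q$.
Such a tuple is determined by its norm, which can be any element of $\Lambda_1\Nm\gamma$, and $a_1$ acts on the norm by conjugation. This gives the bijection.

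The $q$ components of $\delta^q$ are conjugate to $\Nm\delta$, so $q\,\ell(\delta)=\ell(\delta^q)=\sqrt q\,\ell(\Nm\delta)$.
If $\Nm\delta$ has a unique axis, then $\Min(\delta^q)$ is a product of $q$ oriented lines. It contains $\Min(\delta)$.
The linear part of $\delta$ on this flat is a cyclic permutation of the coordinates, so $\delta$ has a unique axis.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop-upper}]
By Theorem \ref{thm-split}, it suffices to count the $\Gamma'$-classes in one coset $\Gamma'\gamma$.
Split $X$ into blocks: the factor $X_0$, if it is not a point, and one product for each cycle of $\theta(\gamma)$ on $\{1,\dots,k\}$.
A $\Gamma'$-class is a tuple of classes, one for each block, and the squares of their lengths add up.

Consider a block of entropy $h'$ which carries $s'$ cycles of $\theta(\gamma)$. Its number of classes of length at most $t$ is
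\begin{equation}\label{eq-block}
O\big(e^{h't}(1+t)^{-(s'+1)/2}\big).
\end{equation}
For $X_0$, this is the symmetric case, applied to the finite extension $\langle\Gamma_0,\gamma|_{X_0}\rangle$ of $\Gamma_0$.
For a cycle of length $q$, we have $s'=1$ and $h'=\sqrt q\,h_{Y_1}$.
We then apply Lemma \ref{lem-norm}, and Theorem \ref{thm-rankone}(a) to the finite extension $\langle\Lambda_1,\Nm\gamma\rangle$ of $\Lambda_1$.

It remains to check that \eqref{eq-block} is stable under products.
Take two blocks with data $(h_1,s_1)$ and $(h_2,s_2)$, and set $h'^2=h_1^2+h_2^2$.
Group the pairs of lengths $(t_1,t_2)$ in the disc of radius $t$ by unit squares.
Since $h_1,h_2>0$, for a small $a>0$ the pairs with $\min(t_1,t_2)\leq at$ contribute $O(e^{(h'-u)t})$.
By \eqref{eq-laplace}, the other pairs contribute
$$O\big(t^{-(s_1+1)/2}\,t^{-(s_2+1)/2}\,t^{1/2}e^{h't}\big)=O\big(t^{-(s_1+s_2+1)/2}e^{h't}\big).$$
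The proposition follows by induction on the number of blocks.
\end{proof}

\section{Counting cyclic conjugacy classes}\label{sec-cyclic}

We first deduce from Theorem \ref{thm-rankone} a weak form of Chebotarev's theorem.

\begin{lem}\label{lem-chebotarev}
Let $L$ be as in Theorem \ref{thm-rankone} and torsion-free. Let $\Lambda\lhd L$ with $L/\Lambda$ cyclic of order $n$.
The number of $\Lambda$-classes of elements of length at most $t$ whose image generates $L/\Lambda$ is equivalent to $\frac{\varphi(n)}n\,\frac{e^{h_Yt}}{h_Yt}$.
\end{lem}

\begin{proof}
For $j|n$, let $\nu_j(t)$ be the number of $\Lambda$-classes of length at most $t$ whose image in $L/\Lambda$ has order $j$.
For $d|n$, let $L_d<L$ be the subgroup containing $\Lambda$ with index $d$.
Apart from $O(e^{(h_Y-u)t})$ classes, the elements of length at most $t$ have a unique axis and are not proper powers in $L$, so they generate their centralizer.
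The $L_d$-class of such an element of $L_d$ splits into $d/j$ classes under $\Lambda$, where $j$ is the order of its image.
Theorem \ref{thm-rankone}(b) for $L_d$ gives
$$\sum_{j|d}j\,\nu_j(t)\sim d\,\frac{e^{h_Yt}}{h_Yt}.$$
We conclude by M\"obius inversion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-count}]
For $r=1$, this is Theorem \ref{thm-rankone}(b). Assume that $r\geq2$.
By Proposition \ref{prop-upper}, there are $O(e^{hT}T^{-3/2})$ non-cyclic classes in $[\Gamma](T)$.
If $c(\Gamma)=0$, there is no other class.
If $X$ is symmetric, we conclude by Theorem \ref{thm-trace}(ii).

In the remaining case, $\Theta$ is transitive on $\Pi$ and $k\geq1$, so $X=Y_1\times\dots\times Y_r$ and $h=\sqrt r\,h_{Y_1}$.
Set $Q:=\Gamma/\Gamma'$, and let $Q^{cyc}$ be the set of cosets of cyclic elements.
For $x\in Q^{cyc}$, denote by $N_x(T)$ the number of $\Gamma'$-classes in $x$ of length at most $T$.

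\medskip\noindent\textbf{Step 1:} the norms generate a torsion-free group.
Fix $x\in Q^{cyc}$ and $\gamma\in x$. Set $L:=\langle\Lambda_1,\Nm\gamma\rangle$ and $n:=[L:\Lambda_1]$.
The element $\gamma^{rj}$ lies in $\Gamma'$ if and only if $(\Nm\gamma)^j\in\Lambda_1$, so $\ord(x)=rn$.
Suppose that $\beta\in\Lambda_1(\Nm\gamma)^j$ has finite order.
Its conjugates by $1,\gamma,\dots,\gamma^{r-1}$ act on the $r$ different factors.
Their product is an element of finite order of $\Gamma'\gamma^{rj}\subset\Gamma$. Hence $\beta=1$, and $L$ is torsion-free.

\medskip\noindent\textbf{Step 2:} averaging over the generators of $\langle x\rangle$.
For $j\in(\Z/rn\Z)^\times$, we have $x^j\in Q^{cyc}$ and $\Nm(\gamma^j)=(\Nm\gamma)^j$.
As $j$ varies, each generator of $L/\Lambda_1$ is obtained equally often.
By Lemmas \ref{lem-norm} and \ref{lem-chebotarev}, the average of $N_{x^j}(T)$ over these $j$ is equivalent to $\frac1n\frac{e^{hT}}{hT}$.
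Grouping the elements of $Q^{cyc}$ by the subgroup they generate, we get
\begin{equation}\label{eq-average}
\sum_{x\in Q^{cyc}}\ord(x)N_x(T)\sim r\,|Q^{cyc}|\,\frac{e^{hT}}{hT}.
\end{equation}

\medskip\noindent\textbf{Step 3:} from $\Gamma'$-classes to $\Gamma$-classes.
By Lemma \ref{lem-norm} and Theorem \ref{thm-rankone}(c), all but $O(e^{(h-u)T})$ cyclic classes of $[\Gamma](T)$ have a unique axis.
By Proposition \ref{prop-upper}, only $O(Te^{hT/2})$ classes consist of proper powers.
For every other cyclic class, $\Gamma_\gamma=\langle\gamma\rangle$.
Such a class splits into $|Q|/\ord(x)$ classes under $\Gamma'$, where $x$ is the image of $\gamma$.
By \eqref{eq-average}, the number of cyclic classes in $[\Gamma](T)$ is equivalent to
$$\frac{r\,|Q^{cyc}|}{|Q|}\,\frac{e^{hT}}{hT}.$$
Finally, $|Q^{cyc}|/|Q|$ is the proportion of $r$-cycles in $\Theta$, which equals $c(\Gamma)/r$.
\end{proof}

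\section{Equidistribution of closed geodesics}\label{sec-equi}

We combine Theorem \ref{thm-count} with the classical entropy argument.

\begin{proof}[Proof of Theorem \ref{thm-equi}]
By \cite{Kn05}, the geodesic flow of a compact locally symmetric space of non-compact type has a unique measure of maximal entropy.
It is enough to know this for a finite cover of $V$, because lifting a measure preserves its entropy.

Fix $\delta>0$ smaller than a quarter of the injectivity radius of $V$.
Let $W_T$ be the set of classes whose length lies in $(T-\delta,T]$.
By Theorem \ref{thm-count}, $|W_T|\sim(1-e^{-h\delta})\,c(\Gamma)e^{hT}/hT$.
Pick a unit tangent vector on the chosen geodesic of each class of $W_T$.

Suppose that two of these geodesics stay $\delta$-close during the time $[0,T]$.
They have lifts which stay $\delta$-close, and which are axes of representatives $\gamma,\gamma'$ of the two classes.
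If $x$ is the initial point of the first lift, then $d(\gamma x,\gamma'x)\leq3\delta$, so $\gamma=\gamma'$.
Hence our vectors form a $(T,\delta)$-separated set, of cardinality $e^{hT+o(T)}$.
By Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wa}, every limit point of the averages over their orbit segments of length $T$ has entropy $h$.
Therefore
$$\frac1{|W_T|}\sum_{[\gamma]\in W_T}\mathcal P_\gamma\longrightarrow m_\Gamma.$$
It remains to sum over the windows $W_{T-j\delta}$, $j\geq0$.
By Theorem \ref{thm-count}, those with $j\geq J$ carry an asymptotic proportion $e^{-h\delta J}$ of $[\Gamma](T)$, and we let $J$ tend to infinity.
\end{proof}

\section{Irreducible lattices with cyclic elements}\label{sec-examples}

\begin{proof}[Proof of Theorem \ref{thm-examples}]
The permutation $\theta(\gamma)$ is an automorphism of the Dynkin diagram.
If it is an $r$-cycle, then $\gamma$ permutes the de Rham factors transitively, and the diagram of each factor is a tree whose automorphism group is transitive on the vertices.
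Such a diagram has one vertex or is of type $A_2$.

Conversely, let $X=Y^q$ be as in the statement, $G=\Isom(X)^0$, and let $\mathfrak g$ be the Lie algebra of $\Isom(Y)$.
We construct a torsion-free, cocompact, irreducible lattice for which $\Theta$ is generated by an $r$-cycle.
Then $c(\Gamma)=\varphi(r)$ and Theorem \ref{thm-count} applies.

\medskip\noindent\textbf{Step 1:} an arithmetic group.
We adapt Borel's construction \cite{Bo}.
He shows that $\mathfrak g$ has a $\Q$-form $\mathfrak k_\Q\oplus\mathfrak p_\Q$ compatible with a Cartan decomposition.

Let $F_0=\Q(\sqrt2)$, with its real places $v_+$ and $v_-$ labelled by the sign of $\sqrt2$.
Choose a prime $p\equiv1\pmod{4q}$ and an even Dirichlet character modulo $p$ of order $2q$.
Its product with the quadratic character of $F_0(2^{1/4})/F_0$ is a Galois character of $F_0$.
This product has order $2q$, as one sees on the inertia group at $p$.
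It defines a cyclic extension $E/F_0$ of degree $2q$, in which $v_+$ splits completely and $v_-$ becomes complex.
Let $\tau$ generate its Galois group, set $E^\pm:=\{x\in E\ |\ \tau^qx=\pm x\}$ and
$$\mathfrak h:=(\mathfrak k_\Q\otimes E^+)\oplus(\mathfrak p_\Q\otimes E^-).$$
This is a Lie algebra over the totally real field $E^+$.
Its completion is $\mathfrak g$ at the $q$ places above $v_+$, and is compact at the other places.
The map $\tau$ is a $\Q$-linear automorphism of $\mathfrak h$.
It permutes the $q$ copies of $\mathfrak g$ cyclically, and $\tau^q$ is the Cartan involution on each of them.
In type $A_2$, the geodesic symmetry exchanges the two simple roots. So in all cases $\theta(\tau)$ is an $r$-cycle.

Let $\mathfrak h_\Z\subset\mathfrak h$ be a $\tau$-stable lattice and $\hat\Gamma$ the group of automorphisms of the $\Q$-Lie algebra $\mathfrak h$ which preserve it.
Since $\mathfrak h$ embeds in a compact Lie algebra, it has no non-zero nilpotent element.
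By the Borel--Harish-Chandra theorem and Godement's criterion, $\hat\Gamma$ is a cocompact lattice in $\mathrm{Aut}(\mathfrak h\otimes_\Q\R)$.
It acts faithfully on $\mathfrak g^q$, so it is a cocompact lattice in $\mathrm{Aut}(\mathfrak g^q)=\Isom(X)$.
It is irreducible, because $\hat\Gamma\cap G$ acts faithfully on each copy of $\mathfrak g$.

\medskip\noindent\textbf{Step 2:} a cyclic element of infinite order.
The orders of the torsion elements of $\mathrm{GL}(\mathfrak h_\Z)$ divide some integer $n$.
Suppose that $(\tau g)^n=1$ for all $g\in\hat\Gamma\cap G$.
By Borel density, this holds for all $g\in G$.
But $\tau G$ contains an element of $e^H\hat M$, which translates a geodesic.
So the coset $\tau(\hat\Gamma\cap G)$ contains an element $\gamma$ of infinite order.

\medskip\noindent\textbf{Step 3:} removing the torsion.
Let $C$ be the closure of $\langle\gamma\rangle$ in the compact group $\mathrm{GL}(\mathfrak h_\Z\otimes\hat\Z)$.
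For every prime $l$, its image in $\mathrm{GL}(\mathfrak h_\Z\otimes\Z_l)$ is infinite and virtually pro-$l$.
So all Sylow subgroups of the procyclic group $C$ are infinite, and $C\simeq\hat\Z$ is torsion-free.

For $j\geq3$, let $\Gamma_j$ be generated by $\gamma$ and by the elements of $\hat\Gamma\cap G$ congruent to $1$ modulo $j!$.
Suppose that every $\Gamma_j$ contains a torsion element $\beta_j\neq1$.
Then $\beta_j^n=1$, the element $\beta_j$ is congruent to a power of $\gamma$ modulo $j!$, and $\beta_j\not\equiv1\pmod3$ by Minkowski's lemma.
A limit point of $(\beta_j)$ is then a non-trivial torsion element of $C$, a contradiction.
So some $\Gamma:=\Gamma_j$ is torsion-free.
It has finite index in $\hat\Gamma$, and $\Theta$ is generated by the $r$-cycle $\theta(\tau)$.
\end{proof}

\end{document}
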